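\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dor}{\vec{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\Ga}{\Gamma}

\title{Random branched covers of the sphere and the Brownian map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Choose uniformly a rational function of degree $n$ whose critical values are the $(2n-2)$th roots of unity, and pull back the spherical metric. We prove that the resulting surface, rescaled by $n^{-1/4}$, converges to the Brownian map. The same holds for the graph of a uniform minimal transitive factorization of the identity into transpositions, and for uniform increasing quadrangulations. This confirms a prediction of Duchi, Poulalhon and Schaeffer. The proof encodes covers by Cayley trees embedded in the real line. A symmetry of factorizations shows that all the natural distances are comparable, and a subadditivity argument shows that they are asymptotically proportional.
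\end{abstract}

\maketitle

\section{Introduction}
Many formulas about trees are also formulas about branched covers of the sphere. The basic example goes back to Hurwitz~\cite{Hu} (see~\cite{GJ97} for a proof). A permutation of $[n]=\{1,\ldots,n\}$ with cycle lengths $\mu_1,\ldots,\mu_\ell$ can be written as a product of $n+\ell-2$ transpositions generating a transitive group in exactly
\begin{equation}\label{eq:Hurwitz}
(n+\ell-2)!\;n^{\ell-3}\prod_{i=1}^{\ell}\frac{\mu_i^{\mu_i}}{(\mu_i-1)!}
\end{equation}
ways. For $\ell=1$ this is Cayley's number $n^{n-2}$, and the covers are polynomials. Polynomials with arbitrary critical points are encoded by the cacti counted in~\cite{GJ92}. Bernardi and Morales~\cite{BM} showed that this count, and the counts of embedded trees in~\cite{BMC}, follow from simple symmetries. For $\ell=n$ the covers are the generic rational functions of degree $n$, and they no longer look like trees.

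In this paper we determine what they do look like. We prove that a random cover of this kind converges, as a metric space, to the Brownian map (Theorem~\ref{thm:main}).

The numbers~\eqref{eq:Hurwitz} have the asymptotic behavior typical of planar maps, which led Zvonkine~\cite{Zv} to view covers as a model of two-dimensional gravity. Duchi, Poulalhon and Schaeffer~\cite{DPS1,DPS2} encoded covers by trees. Their encoding records an \emph{oriented} distance from a marked point, which is of order $n^{1/4}$, and they conjectured that the undirected geometry is that of the Brownian map. To our knowledge even the order of the diameter was open. The convergence theorems of Le Gall~\cite{LG13} and Miermont~\cite{Mi} start from a tree that records the metric itself. Curien and Le Gall~\cite{CLG} showed how to pass to a modified metric on triangulations, by cutting them into thin layers and using subadditivity in a stationary half-plane model. Carrance~\cite{Ca} used that method to pass from oriented to undirected distances in Eulerian triangulations.

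We also cut into layers. In our setting, however, a level line carries a real parameter at each of its points, and no stationary model is at hand. We define the time constant by the \emph{worst} boundary condition, and we then show that any shortcut in a random cover could be planted below that boundary. This takes place directly on the tree, in Section~\ref{sec:layers}. Sections~\ref{sec:trees} and~\ref{sec:limits} prepare the ground.

The other new ingredient is a symmetry in the spirit of~\cite{BM}, which we can explain at once. Let $m=2n-2$, and let $(\tau_1,\ldots,\tau_m)$ be a uniform transitive factorization of the identity of $[n]$ into transpositions. Let $G$ be the multigraph on $[n]$ with edges $\tau_1,\ldots,\tau_m$.

\begin{lemma}\label{lem:symmetry}
Let $t_1,\ldots,t_k$ be transpositions forming the edges of a self-avoiding path, and let $i_1,\ldots,i_k\in[m]$ be distinct. Whatever these indices are,
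$$\PP(\tau_{i_1}=t_1,\ldots,\tau_{i_k}=t_k)=\frac{(m-k)!}{m!}\,n^{-k}\,\frac{(k+1)^{k+1}}{k!}.$$
\end{lemma}
\begin{proof}
The substitution $(\tau,t)\mapsto(t,t\tau t)$ moves a factor $t$ to the left without changing $t$, the product, or the generated group. Using it repeatedly, we bring the $k$ prescribed factors to the front in a bijective way. Their product is a $(k+1)$-cycle $\pi$. The other factors have product $\pi^{-1}$, and they generate a transitive group if and only if all $m$ factors do. Now apply~\eqref{eq:Hurwitz} to $\pi^{-1}$ and to the identity.
\end{proof}

Independently of the factorization, let $\theta_1<\cdots<\theta_m$ be the order statistics of $m$ independent uniform points of $[0,1)=\RR/\ZZ$. Call $\theta_i$ the \emph{angle} of the edge $\tau_i$. The \emph{increments} of a path of $G$ are the distances in $\RR/\ZZ$ between the angles of its consecutive edges. We write w.h.p.\ for ``with probability tending to $1$ as $n\to\infty$''.

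\begin{lemma}\label{lem:increments}
For every $\de>0$ there is $\eta>0$ such that, w.h.p., every self-avoiding path of $G$ with $k\geq\log n$ edges has at most $\de k$ increments smaller than $\eta$.
\end{lemma}
\begin{proof}
There are at most $n^{k+1}$ sequences of vertices, and $m!/(m-k)!$ ways to assign $k$ of the uniform points to the edges. By Lemma~\ref{lem:symmetry}, the expected number of paths whose sequence of angles lies in a set $A\subset(\RR/\ZZ)^k$ is therefore at most
$$n\,\frac{(k+1)^{k+1}}{k!}\,|A|\leq n\,e^{3k}|A|.$$
The sequences with more than $\de k$ small increments have measure at most $2^k(2\eta)^{\de k}$. This is less than $e^{-5k}$ if $\eta$ is small, and we conclude by summing over $k\geq \log n$.
\end{proof}

\section{The scaling limit of random covers}\label{sec:main}
Give the sphere the round metric in which the equator is $\RR/\ZZ$. The factorization $(\tau_1,\ldots,\tau_m)$ is the monodromy of a cover $f\colon X_n\to S^2$ of degree $n$, where $X_n$ is a sphere and $f$ has one simple branch point above each $\theta_i$. We allow two choices of angles: the \emph{random angles} above, and the \emph{regular angles} $\theta_i=(i-1)/m$. With regular angles and $n\geq3$, the cover $f$ is uniform among the rational functions of degree $n$ whose critical values are the $m$th roots of unity, up to a change of coordinate in the source.

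The two hemispheres lift to $n$ \emph{black faces} and $n$ \emph{white faces}, each of perimeter $1$. The equator lifts to a $4$-regular graph, called the \emph{galaxy}. Its vertices are the branch points, and its edges have a length and an orientation. The black faces are the vertices of $G$, and $\tau_i$ joins the two black faces that meet above $\theta_i$. The dual of the galaxy is the \emph{increasing quadrangulation} of~\cite{DPS1}. We consider four distances:
\begin{itemize}
\item $d_S$, the pullback of the spherical metric;
\item $d_G$, the graph distance in $G$;
\item $d_Q$, half the graph distance in the increasing quadrangulation;
\item $\dor(x,y)$, the length of a shortest oriented path from $x$ to $y$ in the galaxy.
\end{itemize}
A point of the galaxy will always come with a black face containing it, which is a real choice only at the vertices. In this way all four are defined on the galaxy.

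Let $\ee$ be a normalized Brownian excursion. Given $\ee$, let $Z$ be the continuous centered Gaussian process on $[0,1]$ with covariance $\min_{[s,t]}\ee$. It is H\"older continuous of every order less than $1/4$. Put $Z_*=\min Z$ and
$$d_\ee(s,t)=\ee_s+\ee_t-2\min_{[s,t]}\ee,\qquad D^\circ(s,t)=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\ \min_{[0,s]\cup[t,1]}Z\Big)$$
for $s\leq t$. Let $D^*$ be the largest pseudo-metric that is bounded by $D^\circ$ and vanishes on $\{d_\ee=0\}$. The \emph{Brownian map} is the space $\mathbf{S}=[0,1]/\{D^*=0\}$, with the metric $D^*$ and the image of Lebesgue measure. We use three known facts.
\begin{itemize}
\item[(B1)] $\mathbf{S}$ is almost surely homeomorphic to the sphere~\cite{LGP,LG13}.
\item[(B2)] If $U,U'$ are independent and uniform in $[0,1]$, then $D^*(U,U')$ has the law of $Z_U-Z_*$ \cite[Corollary 7.3]{LG13}.
\item[(B3)] If $U_1,\ldots,U_8$ are independent and uniform, then $\PP(\max_i Z_{U_i}-Z_*\leq r)\leq Cr^{31}$ \cite[Lemma 6.1]{LG10}.
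\end{itemize}

\begin{thm}\label{thm:main}
Let $\si=\si_n=(n/9)^{1/4}$. There are constants $c_S,c_G,c_Q\in(0,\infty)$ such that the following holds, for random or regular angles and for each $\Ga\in\{S,G,Q\}$.
\begin{enumerate}
\item[(i)] In probability, $\si^{-1}\sup_{x,y}|d_\Ga(x,y)-c_\Ga\,\dor(x,y)|\to0$.
\item[(ii)] The surface $X_n$ (for $\Ga=S$), the graph $G$ (for $\Ga=G$) and the increasing quadrangulation (for $\Ga=Q$), equipped with the metric $d_\Ga/(c_\Ga\si)$ and the uniform probability measure, converge in distribution to the Brownian map for the Gromov--Hausdorff--Prokhorov topology.
\end{enumerate}
\end{thm}

\noindent\textbf{Remark.} The constants $c_\Ga$ come from subadditivity, and we do not know their values. For $\dor$ the normalization $\si$ is exact. The branch values always lie on a great circle; we do not treat other positions.\\

We record some immediate consequences. The second one involves the integrated super-Brownian excursion (ISE), which is the occupation measure of $Z$, and the limit of the vertical profiles studied in~\cite{BMC}.

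\begin{cor}
For $\Ga\in\{S,G,Q\}$, the diameter for $d_\Ga$, divided by $n^{1/4}$, converges in distribution to a positive and finite random variable. The empirical measure of the distances from a uniform point, divided by $c_\Ga\si$, converges in distribution to ISE, translated so that its support starts at $0$. Moreover $\sup_{x,y}|\dor(x,y)-\dor(y,x)|=o(n^{1/4})$ in probability.
\end{cor}

The remaining sections prove Theorem~\ref{thm:main}. Until the last paragraph the angles are random.

\section{Covers and embedded Cayley trees}\label{sec:trees}
The construction in this section is a continuous version of the mobiles of~\cite{BDG,DPS2}. We break ties at random, which makes the law of the tree particularly simple.

A \emph{lens} is a disc whose boundary consists of two copies of an interval $[y,y+1]$ of \emph{heights}. They are called the black side and the white side, and they meet at the \emph{bottom} and at the \emph{top}. A chord from the bottom to the top divides the lens into a black face and a white face. A \emph{lens tree} of size $n$ is built from $n$ labeled lenses and a Cayley tree on $[n]$. For each edge of the tree, a thin band, called a \emph{tie}, joins the black side of one of the two lenses to the white side of the other, at equal heights. Thus each edge carries an orientation and two numbers $\alpha,\beta\in[0,1]$, the heights of the tie above the two bottoms. In a \emph{uniform} lens tree the Cayley tree, all these data, and the height of one lens modulo $1$ are independent and uniform.

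A lens tree is a disc. Its boundary, the \emph{contour}, has length $2n$. We follow it upward on black sides and downward on white sides, and we let $L(t)$ be the height at time $t$. The function $L$ has one peak and one valley for each lens (its top and bottom), and one peak and one valley for each tie. The valleys almost surely have distinct heights.

The \emph{closure} is obtained in two steps. First, identify $s$ and $t$ when $L(s)=L(t)$ is the minimum of $L$ on one of the two arcs between $s$ and $t$. This glues black sides to white sides and gives a sphere, in which the contour has become a binary tree whose leaves are the peaks. Second, contract every chord, and a cross-cut of every tie. This attaches each leaf to a valley. Every face now has perimeter $1$, and the height modulo $1$ extends to a branched cover of degree $n$. Four faces meet at each valley except the lowest one, which is a regular point $\rho$.

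\begin{prop}\label{prop:closure}
The closure of a uniform lens tree is distributed as $X_n$, together with a point $\rho$ that is uniform on the galaxy. Away from the vertices, $\dor(\rho,\cdot)=L-\min L$.
\end{prop}
\begin{proof}
Along an oriented path of the closure, the height grows at unit speed, except for downward jumps at some vertices. The binary tree joins $\rho$ to any point without jumps. This proves the formula for $\dor$.

Conversely, take a cover and a generic point $\rho$ of its galaxy, and treat $\rho$ as a vertex of degree $2$. The function $\dor(\rho,\cdot)$ grows at unit speed along each edge, and then drops by a nonnegative integer at the end of the edge. The drops around a face add up to $1$. Hence there are exactly $n$ edges with drop $1$, and they match the black faces with the white faces. One of them ends at $\rho$. Every other vertex has an incoming edge with drop $0$. So $n-1$ branch points have one incoming edge with drop $1$, and the other $n-1$ have two incoming edges with drop $0$.

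Detach each edge with drop $1$ from its endpoint. At each branch point of the second kind, choose one of the two incoming edges and detach it. What is left of the galaxy is a tree rooted at $\rho$. Its complement is therefore a disc, formed by the faces joined along a tree. The matched pairs of faces are lenses, and the other gaps are ties. We obtain a lens tree, and this construction is inverse to the closure.

Each pointed cover thus comes from exactly $2^{n-1}$ lens trees. The angles of $\rho$ and of the branch points are the heights of the bottoms and of the ties, modulo $1$. They are obtained from the $2n-1$ uniform parameters of the lens tree by a change of variables that preserves Lebesgue measure. The result follows.
\end{proof}

Choose a uniform point $x$ of the contour, start the time there, and translate the heights so that $L(0)=0$. Given the cover, $x$ and $\rho$ are independent uniform points. We write $\Delta=-\min L=\dor(\rho,x)$.

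The rooted lens tree is the following \emph{free tree} conditioned to have $n$ lenses. Start with a lens and a uniform point on its boundary. On each lens, ties to children appear as a Poisson process of rate $1/2$ on both sides. Each child is tied by a uniform point of its side of the opposite color. The number of lenses $|T|$ is the total progeny of a Poisson$(1)$ branching process, so $\PP(|T|=n)\asymp n^{-3/2}$. The subtree hanging from a tie is called a \emph{planted tree}. Along a line of descent, the heights of the ties form a random walk whose steps are differences of two independent uniform variables in $[0,1]$. The steps have variance $1/6$, and the same holds for the heights of the bottoms.

Let $H(t)$ be the generation of the lens visited at time $t$.

\begin{prop}\label{prop:snake}
In distribution for the uniform topology,
$$\big(H(2nt)/(2\sqrt n),\ L(2nt)/\si\big)_{0\leq t\leq1}\longrightarrow(\ee,Z).$$
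\end{prop}
\begin{proof}
The contour visits the children of each lens in uniform order, independently for different lenses. So the underlying plane tree is a conditioned Poisson Galton--Watson tree, and the first coordinate converges~\cite{Al}. The order of the children is not independent of their heights, and we deal with this by symmetrization, as in~\cite{AA}.

Given the unordered tree, the differences of heights along the edges are independent, bounded and centered. With an independent uniform order the statement would hold by~\cite{JM}. Hence the rescaled heights are asymptotically equicontinuous with respect to the rescaled tree distance. This property does not involve the order, so the pair is tight.

Now sample $k$ uniform times. Their order is determined by the unordered tree, by the positions of the sampled points on their lenses, and by $O(k)$ ties of the subtree that they span. Conditionally on these data, the central limit theorem applies to the other edges of that subtree. So the ordered subtree, with its lengths and heights, converges to its analogue for $(\ee,Z)$. The scale is right because $\frac16\cdot2\sqrt n=\si^2$. Letting $k\to\infty$ identifies every subsequential limit.
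\end{proof}

\section{Local metrics and their subsequential limits}\label{sec:limits}
A \emph{slide} is a path in the galaxy, with no constraint on orientation. A \emph{$G$-hop} joins two points whose black faces are equal or adjacent in $G$. A \emph{$Q$-hop} joins two points whose black faces border a common white face. A \emph{chain} is a succession of such moves. A \emph{local metric} is the least cost of a chain under one of the following rules.
\begin{itemize}
\item Only slides are allowed, and a slide of length $\ell$ costs $\ell$. This metric is $d_S$, because a path across a hemisphere can be replaced by an arc of its boundary. In this case we put $M=1$.
\item For $\Ga\in\{G,Q\}$ and $M\geq1$, a slide of length $\ell$ costs $1+M\ell$ and a $\Ga$-hop costs $1$. We call this metric $d_{\Ga,M}$.
\end{itemize}

\begin{lemma}\label{lem:compare}
There is a constant $C$ such that, w.h.p., every local metric $d$ satisfies
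\begin{equation}\label{eq:compare}
\dor\leq d_G+1\leq C\,d+C\log n.
\end{equation}
Moreover, for $\Ga\in\{G,Q\}$ and $\de>0$, if $M$ is large enough then w.h.p.
\begin{equation}\label{eq:approx}
d_{\Ga,M}-1\leq d_\Ga\leq(1+\de)\,d_{\Ga,M}+C\log n.
\end{equation}
\end{lemma}
\begin{proof}
The boundary of a black face is an oriented cycle of length $1$, so $\dor\leq d_G+1$. The first inequality in~\eqref{eq:approx} is clear.

Take a chain of cost $w$. Replace each hop by a slide of length at most $2$ along the faces involved. The successive black faces form a walk in $G$. Erase its loops chronologically, to get a self-avoiding path with $k$ edges. The increments of this path add up to at most $2w$. By Lemma~\ref{lem:increments} with $\de=1/2$, we have $k\leq Cw+C\log n$, which proves~\eqref{eq:compare}.

For~\eqref{eq:approx}, note that the surviving edges of any one move are consecutive in the path. Those coming from a hop can be traversed in a single step of $d_\Ga$. Those coming from a slide of length $\ell$ can be traversed in $1+j$ steps, where $j$ is the number of increments between them, and these increments add up to at most $\ell$. Let $\eta$ be given by Lemma~\ref{lem:increments} for a parameter $\de'$, and let $M\geq1/\eta$. At most $M\ell$ of these $j$ increments are at least $\eta$. In the whole path, at most $\de'k+\log n$ increments are smaller than $\eta$. So the number of steps is at most $w+\de'k+\log n$, and we take $\de'$ small.
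\end{proof}

From now on we fix a local metric $d$, and we regard it as a function of two contour times. This is unambiguous up to $O(1)$. The \emph{descending line} of a time $t$ is the path from $t$ to $\rho$ in the binary tree. It is a slide whose length equals the loss of height. Following the descending lines of $s$ and $t$ until they merge gives
\begin{equation}\label{eq:upper}
d(s,t)\leq M\Big(L(s)+L(t)-2\max\big(\min_{[s,t]}L,\min_{[0,s]\cup[t,2n]}L\big)\Big)+O(1).
\end{equation}
By Proposition~\ref{prop:snake}, the functions $d(2ns,2nt)/\si$ are therefore tight in $C([0,1]^2)$. Any subsequence has a further subsequence along which they converge to a pseudo-metric $D$, jointly with the convergence in Proposition~\ref{prop:snake}. We fix such a subsequence, and we use Skorokhod's representation to make the convergence almost sure.

By~\eqref{eq:upper} we have $D\leq MD^\circ$. A pair of times with $d_\ee(s,t)=0$ is a limit of pairs of times spent on a common lens, as in~\cite[Proposition 3.3]{LG07}, so $D(s,t)=0$ for such a pair. Hence $D\leq MD^*$.

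\begin{lemma}\label{lem:topology}
Almost surely, $D(s,t)=0$ implies $D^*(s,t)=0$. In particular $D$ and $D^*$ define the same topology on $\mathbf{S}$.
\end{lemma}
\begin{proof}
Let $I(r)=\int_0^1|\{t:D(s,t)<r\}|^8\,ds$. The point $\rho$ is uniform, so~\eqref{eq:compare} and (B3) give
$$\EE\, I(r)\leq\PP\big(\max_{i\leq8}Z_{U_i}-Z_*\leq Cr\big)\leq C'r^{31}.$$
By Fatou's lemma, $\liminf_{r\to0}r^{-31}I(r)<\infty$ almost surely.

Suppose that $D(s,t)=0$ and $D^*(s,t)>0$. The corresponding points of the galaxy are joined by chains of cost $o(\si)$. Such a chain gives a sequence of contour times, in which consecutive times are either on a common lens or identified by the closure. Limits of such pairs satisfy $d_\ee=0$ or $D^\circ=0$. So the images of these sequences in $\mathbf{S}$ have a connected subsequential Hausdorff limit. It contains $s$ and $t$, and $D(s,\cdot)$ vanishes on it.

For small $r$, this connected set contains the centers of at least $\mathrm{const}/r$ disjoint $D^*$-balls of radius $r$. Each ball has measure at least $r^{17/4}$, because $Z$ is H\"older continuous. Their union has measure at least $\mathrm{const}\cdot r^{13/4}$ and lies within $D$-distance $Mr$ of $s$. Hence $I(3Mr)\geq\mathrm{const}\cdot r^{117/4}$. This is a contradiction, since $117/4<31$.
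\end{proof}

\section{The cost of crossing a layer}\label{sec:layers}
The aim of this section is to show that $d(x,\rho)$ is asymptotically proportional to $\Delta$.

Fix a level $a\leq-1$. A lens is \emph{upper} if all the ties between it and the root are higher than $a$. An upper lens whose bottom is below $a$ is a \emph{boundary lens}. The contour goes down through height $a$ on the white side of a boundary lens. It then runs around the part of that lens below $a$, and around the subtrees tied to that part, and comes back to height $a$ on the black side. We call this interval of time a \emph{lower arc}. Outside the lower arcs we have $L>a$. The closure therefore identifies the end of each lower arc with the beginning of the next one, and we call the resulting points the \emph{gates} of level $a$.

A time inside a lower arc is glued only to times in lower arcs, and the gluing depends only on the cyclic concatenation of these arcs. Consequently, every chain from $x$ to $\rho$ touches or uses a face of a boundary lens, and so passes within distance $O(1)$ of a gate.

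\begin{lemma}\label{lem:gates}
Let $\eta>0$. Almost surely along our subsequence, there is $r_0>0$ such that, for all large $n$ and all $a\in[-\Delta+\eta\si,-\eta\si]$, the set of gates of level $a$ has diameter at least $r_0\si$.
\end{lemma}
\begin{proof}
Otherwise some sequence of sets of gates converges to a single point $p$ of $\mathbf{S}$. The value of $Z$ at $p$ is strictly between $Z_*$ and $0$, so $p$ differs from the limits of $x$ and $\rho$. By (B1), these two limits are joined by a path avoiding $p$. By Lemma~\ref{lem:topology}, this path stays at positive $D$-distance from $p$, and it can be cut into finitely many pieces of arbitrarily small $D$-diameter. For large $n$ we obtain a chain from $x$ to $\rho$ that stays far from the gates, which is impossible.
\end{proof}

A \emph{boundary condition} is a finite sequence $h=(h_1,\ldots,h_N)$ in $(0,1)$. The \emph{forest} with boundary $h$ is defined as follows. For each $i$, take the part of a lens between its bottom, at height $-h_i$, and height $0$. Put Poisson ties and independent planted trees on it, as in the free tree. Concatenate the $N$ contours cyclically, and close them as before. The gate between $N$ and $1$ is the \emph{base gate}. Lower arcs and gates of negative levels are defined in a forest just as in a tree.

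The Poisson construction gives the \emph{branching property}. In the free tree or in a forest, condition on everything outside the lower arcs of level $a$, including the heights of the boundary lenses. Then the lower arcs form a forest, translated by $a$, whose boundary condition is given by these heights.

The \emph{layer} between two levels $a>a'$ consists of the times that are in lower arcs of level $a$ but not in the interior of lower arcs of level $a'$, together with the identifications between these times. A \emph{crossing} is a chain inside the layer from a gate of level $a$ to a gate of level $a'$.

For an integer $R\geq1$, let $\ka_R$ be the least cost of a crossing from the base gate of a forest to level $-R$. Put $\ka_R=0$ if the forest does not reach that level. The descending line shows that $\ka_R\leq1+MR$. Define
$$A(R)=\sup_h\ \EE_h\,\ka_R.$$
The endpoint of an optimal crossing is determined by the layer. We can use it as the base gate of the forest below, so the branching property gives $A(R+R')\leq A(R)+A(R')$. Hence
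$$c=\lim_{R\to\infty}\frac{A(R)}{R}=\inf_R\frac{A(R)}{R}$$
exists, and $c\leq M$.

\begin{lemma}\label{lem:upper}
For every $\eps>0$, w.h.p.\ $d(x,\rho)\leq(c+\eps)\Delta+\eps\si$. Moreover $c>0$, and there are boundary conditions $h^R$ for which $\ka_R/R\to c$ in probability.
\end{lemma}
\begin{proof}
Choose $R_0$ with $A(R_0)\leq(c+\eps/2)R_0$. Cross successive layers of thickness $R_0$ optimally, each time starting from the gate just reached. The costs are bounded, and their conditional means are at most $A(R_0)$. By Azuma's inequality, the first $j$ crossings cost more than $jA(R_0)+u$ with probability at most $\exp(-u^2/Cj)$, where $C$ depends only on $R_0$ and $M$. This holds in the free tree and in every forest.

Take $j\leq n^{0.3}$ and $u=n^{0.2}$. The bound is then much smaller than $\PP(|T|=n)$, so the estimate survives the conditioning. W.h.p.\ $\Delta\leq n^{0.3}$. Using descending lines for the first layer and for the last incomplete one, we get the first claim. Together with~\eqref{eq:compare}, it implies $c>0$.

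The same bound shows that $\sup_h\PP_h(\ka_R>(c+\eps)R)\to0$. Choose $h^R$ with $\EE\,\ka_R\geq cR-1$. Since $\ka_R/R$ is bounded, it converges to $c$ in probability.
\end{proof}

We now use the boundary conditions $h^R$ to show that cheap crossings are rare. Let $\nu_y$ be the law of a planted tree whose tie has height $y$ and uniform color. For $K\geq5$, let $\nu$ be the measure $\int_{-2}^1\nu_y\,dy$ restricted to the trees that reach height $-K$. Let $u_K$ be its total mass, and let $\mu_K=\nu/u_K$. We have
\begin{equation}\label{eq:reach}
u_K\leq CK^{-2}.
\end{equation}
Indeed, let $g(y)$ be the probability that a tree whose first lens has its bottom at height $y$ reaches below $0$. For $y\geq 0$ we have $g(y)=1-\exp(-\EE\, g(y+\xi))$, where $\xi$ is a step of the random walk. Let $\psi(y)=\min(1,C/y^2)$ for $y>0$, and $\psi=1$ elsewhere. If $C$ is large, then wherever $\psi<1$ we have
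$$\EE\,\psi(y+\xi)\leq\psi(y)+\tfrac12\psi(y)^2\leq-\log(1-\psi(y)).$$
Induction on the number of generations gives $g\leq\psi$, and~\eqref{eq:reach} follows.

Given planted trees $T_1,\ldots,T_k$ reaching height $-K$, concatenate their lower arcs of level $-K$ in a line. Make only those identifications whose defining arc lies within this line. We call the result their \emph{strip}. The gate between $T_j$ and $T_{j+1}$ is the $j$th \emph{junction}. If the same lower arcs appear consecutively in a forest, then every chain in the strip is also a chain in that forest. Say that $(T_1,\ldots,T_k)$ is \emph{cheap} if its strip contains a crossing from some junction to level $-K-R$, of cost at most $(c-\eps)R$.

\begin{lemma}\label{lem:planting}
Fix $k\geq2$ and $\eps>0$. If $R\to\infty$ and $5\leq K\leq\eps R/(2M)$, then $\mu_K^{\otimes k}(\text{cheap})\to0$.
\end{lemma}
\begin{proof}
It suffices to treat crossings from the $j$th junction, for a fixed $j$. Consider the forest with boundary $h^{K+R}$. The planted trees that are tied to its initial lenses and reach height $-K$ form a Poisson process. By Lemma~\ref{lem:upper} this process is nonempty with probability tending to $1$. Its total intensity therefore tends to infinity, and it has at least $k$ points with probability tending to $1$. Given the positions of their ties, these trees are independent. Each is a planted tree at some height $y\in[-1,0]$, conditioned to reach $-K$.

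Before conditioning, such a tree reaches $-K$ with probability at most $u_K$, because this probability decreases with $y$ and does not depend on the color. With probability $e^{-3}$, its first three generations each consist of one lens with exactly one child. The last of these children has a tie of uniform color, whose height has a density bounded below on $[-2,1]$. The three lenses stay above $-K$. So there is an absolute constant $\gamma>0$ such that, after conditioning, the law of the lower arcs of level $-K$ is at least $\gamma$ times their law under $\mu_K$.

Apply this to the last $j$ of these trees before the base gate and to the first $k-j$ after it. Their lower arcs are consecutive, and the descending line of the base gate reaches level $-K$ at their $j$th junction. If their strip has a cheap crossing from that junction, then
$$\ka_{K+R}\leq1+MK+(c-\eps)R\leq1+(c-\eps/2)R.$$
By Lemma~\ref{lem:upper}, this has probability tending to $0$. That probability is at least $(\gamma^k-o(1))$ times the one to be bounded.
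\end{proof}

We return to the tree of size $n$. Fix $r,\de>0$ with $\de<1/2$, and an integer $j\geq1$. Put
$$R=\lfloor r\si\rfloor,\qquad K=\lfloor\de R\rfloor,\qquad a=-jR,\qquad b=a+K.$$
Call \emph{stem} a lens that is tied, below height $b$, to a boundary lens of level $b$. Call \emph{cluster} a planted tree that is tied to a stem and reaches height $a$. The tie of a cluster has height in $[b-2,b+1]$. For large $n$, the lower arcs of level $a$ are exactly those of the clusters, in cyclic order. A gate of level $a$ is thus either a junction between consecutive clusters, or interior to a cluster. We translate the clusters by $-b$ when we speak of cheap sequences.

\begin{lemma}\label{lem:nocheap}
If $\de\leq\eps/(2M)$, then w.h.p.\ no sequence of distinct clusters is cheap.
\end{lemma}
\begin{proof}
Each cluster produces an oscillation of $L$ of size at least $K-2$, so their number is tight by Proposition~\ref{prop:snake}. We may therefore fix the length $k$ of the sequence. By the same proposition, there are at least $\gamma n$ upper lenses of level $b$, with probability close to $1$ if $\gamma$ is small.

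Let $W$ be the number of stems. In the free tree, $\EE\, W$ is the probability that the random walk ever goes below $b$, which is $1$. The total progeny of $w$ Poisson$(1)$ trees takes any given value with probability at most $C/w^2$, by the Borel--Tanner formula. Hence
$$\PP(W\geq B\sqrt n,\ |T|=n)\leq\frac{1}{B\sqrt n}\cdot\frac{C}{B^2n}.$$
So $W\leq B\sqrt n$ in the tree of size $n$, with probability close to $1$ if $B$ is large.

Given the upper part and the stems, the clusters form a Poisson process, whose intensity is at most $W\nu$ once positions are forgotten. Let us count the cheap $k$-tuples in the free tree, on the event that $|T|=n$ and that the two bounds above hold. By the multivariate Mecke formula~\cite[Chapter 4]{LP}, their expected number is obtained by adding $k$ trees, distributed according to the intensity, to an independent free tree $T'$. The tree $T'$ must have at most $B\sqrt n$ stems. Its size is determined by the added trees and is at least $\gamma n$. The expected number is therefore at most
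$$(B\sqrt n\,u_K)^k\;\mu_K^{\otimes k}(\text{cheap})\;\max_{i\geq\gamma n}\PP(|T'|=i).$$
The first factor is bounded, by~\eqref{eq:reach}. The second tends to $0$, by Lemma~\ref{lem:planting}. The third is $O(\PP(|T|=n))$.
\end{proof}

\begin{lemma}\label{lem:junction}
Fix $r$, $j$ and $\de_1\in(0,1)$. With probability tending to $1$ as $n\to\infty$ and then $\de\to0$, every gate of level $a$ is joined to a junction by a slide of length at most $2\de_1R$ in the layer between $a$ and $a-R$.
\end{lemma}
\begin{proof}
Take a gate interior to a cluster. Suppose that $L\geq a-\de_1R$ on the part of the cluster before the gate, or on the part after it. Then the descending lines of the gate and of the corresponding junction merge after at most $\de_1R$, and they provide the slide.

Otherwise the cluster contains two points below $a-\de_1R$ in different lower arcs. Their last common ancestor is an upper lens of level $a$ and belongs to the cluster. So the lowest tie on its ancestral line lies between $a$ and $b$. If this had probability bounded away from $0$, then letting $n\to\infty$ and $\de\to0$ would give the following event positive probability. There are two points of the tree coded by $\ee$ at which $Z<-jr$, and the minimum of $Z$ on the ancestral line of their last common ancestor is exactly $-jr$. Neither point can be an ancestor of the other, so that ancestor is a branch point. But there are countably many branch points, and for each of them this minimum is that of a Brownian path, which has no atom.
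\end{proof}

\begin{prop}\label{prop:radial}
In probability, $\big(d(x,\rho)-c\,\dor(\rho,x)\big)/\si\to0$.
\end{prop}
\begin{proof}
The upper bound is Lemma~\ref{lem:upper}. For the lower bound it is enough to work along our subsequence. Fix $\eps\in(0,c/2)$ and $\eta>0$. Call a level $a=-jR$ \emph{good} if $-\Delta+\eta\si\leq a\leq-\eta\si$. We choose the parameters in order, so that each of the following holds, for large $n$, with probability as close to $1$ as we wish.

First choose $r<\eta/2$ so small that the gates of every good level have diameter at least $20MR$ (Lemma~\ref{lem:gates}). Since $\Delta/\si$ is tight, only boundedly many values of $j$ now matter. Next put $\de_1=\eps/(4M)$, and choose $\de\leq\eps/(2M)$ so small that the conclusion of Lemma~\ref{lem:junction} holds at all good levels. Finally, by Lemma~\ref{lem:nocheap}, no good level has a cheap sequence of clusters.

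We claim that every crossing from a good level $a$ to $a-R$ then costs at least $(c-2\eps)R$. Suppose that one costs less, and let $v$ be its starting gate. By adding a slide at its beginning, we obtain a crossing from a junction, of cost at most $(c-\eps)R$. It stays within distance $MR+O(1)$ of $v$. Some gate of level $a$ is at distance at least $9MR$ from $v$, so some junction $J$ is at distance at least $8MR$ from $v$.

Open the cyclic sequence of clusters at $J$, and form its strip. The only identifications of the layer that are lost lie on the descending line of $J$, between levels $a$ and $a-R$. They are within distance $MR+O(1)$ of $J$, so our crossing does not use them. It is therefore a crossing of the strip, and the sequence of clusters is cheap. This contradiction proves the claim.

Now take any chain from $x$ to $\rho$, and a good level $a$. Consider the last time at which the chain touches or uses a face of an upper lens of level $a$. Consider also the first later time at which it touches or uses a face of a boundary lens of level $a-R$. Between these times the chain lies in the layer, and at an extra cost $O(1)$ it can be completed into a crossing. These portions do not overlap for different good levels. Hence
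$$d(x,\rho)\geq(c-2\eps)(\Delta-2\eta\si-2R)-o(\si).$$
As $\eps$ and $\eta$ are arbitrary, the proof is complete.
\end{proof}

\section{End of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first prove (i) and (ii) for a local metric $d$, with the constant $c$. The points $\rho$ and $x$ are independent and uniform. So Proposition~\ref{prop:radial} says that $d-c\,\dor=o(\si)$ for each pair among finitely many independent uniform points. By~\eqref{eq:upper}, enough such points form an $\eps\si$-net for $d$, with probability close to $1$. By~\eqref{eq:compare} and the triangle inequality, moving either argument to a nearby point of the net changes $\dor$ by $O(\eps\si)$. This proves (i).

A descending line is an oriented path followed backward. By (i), the bound~\eqref{eq:upper} therefore holds with $c$ in place of $M$, up to an error $o(\si)$. So every subsequential limit satisfies $D\leq cD^\circ$, and hence $D\leq cD^*$.

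We finish with Le Gall's re-rooting argument~\cite{LG13}. Since $\rho$ is uniform, Propositions~\ref{prop:closure} and~\ref{prop:radial} show that $D(U,U')$ has the law of $c(Z_U-Z_*)$. By (B2), this is also the law of $cD^*(U,U')$. Two ordered random variables with the same law are almost surely equal. By continuity, $D=cD^*$.

Thus $d(2ns,2nt)/(c\si)$ converges to $D^*(s,t)$ in $C([0,1]^2)$, along the full sequence. Each face has bounded diameter, and the contour spends time $1$ on it. This gives the convergence of metric measure spaces in (ii), and it settles the case $\Ga=S$.

For $\Ga\in\{G,Q\}$, let $c_M$ be the constant of $d_{\Ga,M}$. It is positive and nondecreasing in $M$, and it is bounded because of~\eqref{eq:approx}. Let $c_\Ga$ be its limit. By~\eqref{eq:approx}, the statement (i) for the metrics $d_{\Ga,M}$ implies (i) for $d_\Ga$. Then (ii) follows from (i) and the case $\Ga=S$.

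It remains to pass to regular angles, keeping the same factorization. This does not affect $d_G$ or $d_Q$. W.h.p.\ each angle moves by at most $n^{-1/3}$. The length of an oriented path between two branch points is the difference of their angles plus an integer that does not change, so $\dor$ changes by $O(1)$. Up to $O(1)$, the distance $d_S$ is the least sum of increments of a self-avoiding path of $G$. Each increment changes by at most $2n^{-1/3}$. Lemma~\ref{lem:increments} therefore holds for both choices of angles, and in both cases optimal paths have $O(\si)$ edges in probability. So $d_S$ also changes by $O(1)$, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AA} L.~Addario-Berry and M.~Albenque. The scaling limit of random simple triangulations and random simple quadrangulations. \emph{Ann. Probab.} 45, 2017.
\bibitem{Al} D.~Aldous. The continuum random tree III. \emph{Ann. Probab.} 21:248--289, 1993.
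\bibitem{BM} O.~Bernardi and A.~H. Morales. Counting trees using symmetries. \emph{J. Combin. Theory Ser. A} 123:104--122, 2014.
\bibitem{BMC} M.~Bousquet-M\'elou and G.~Chapuy. The vertical profile of embedded trees. \emph{Electron. J. Combin.} 19(3):P46, 2012.
\bibitem{BDG} J.~Bouttier, P.~Di Francesco and E.~Guitter. Planar maps as labeled mobiles. \emph{Electron. J. Combin.} 11:R69, 2004.
\bibitem{Ca} A.~Carrance. Convergence of Eulerian triangulations. \emph{Electron. J. Probab.} 26, 2021.
\bibitem{CLG} N.~Curien and J.-F. Le Gall. First-passage percolation and local modifications of distances in random triangulations. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52, 2019.
\bibitem{DPS1} E.~Duchi, D.~Poulalhon and G.~Schaeffer. Uniform random sampling of simple branched coverings of the sphere by itself. In \emph{Proceedings of SODA}, 2014.
\bibitem{DPS2} E.~Duchi, D.~Poulalhon and G.~Schaeffer. Bijections for simple and double Hurwitz numbers. arXiv:1410.6521, 2014.
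\bibitem{GJ92} I.~P. Goulden and D.~M. Jackson. The combinatorial relationship between trees, cacti and certain connection coefficients for the symmetric group. \emph{European J. Combin.} 13:357--365, 1992.
\bibitem{GJ97} I.~P. Goulden and D.~M. Jackson. Transitive factorizations into transpositions and holomorphic mappings on the sphere. \emph{Proc. Amer. Math. Soc.} 125:51--60, 1997.
\bibitem{Hu} A.~Hurwitz. Ueber Riemann'sche Fl\"achen mit gegebenen Verzweigungspunkten. \emph{Math. Ann.} 39:1--60, 1891.
\bibitem{JM} S.~Janson and J.-F. Marckert. Convergence of discrete snakes. \emph{J. Theoret. Probab.} 18:615--645, 2005.
\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.
\bibitem{LG07} J.-F. Le Gall. The topological structure of scaling limits of large planar maps. \emph{Invent. Math.} 169:621--670, 2007.
\bibitem{LG10} J.-F. Le Gall. Geodesics in large planar maps and in the Brownian map. \emph{Acta Math.} 205:287--360, 2010.
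\bibitem{LG13} J.-F. Le Gall. Uniqueness and universality of the Brownian map. \emph{Ann. Probab.} 41:2880--2960, 2013.
\bibitem{LGP} J.-F. Le Gall and F.~Paulin. Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere. \emph{Geom. Funct. Anal.} 18:893--918, 2008.
\bibitem{Mi} G.~Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. \emph{Acta Math.} 210:319--401, 2013.
\bibitem{Zv} D.~Zvonkine. An algebra of power series arising in the intersection theory of moduli spaces of curves and in the enumeration of ramified coverings of the sphere. arXiv:math/0403092, 2004.
\end{thebibliography}

\end{document}
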